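\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[One-sided stable minimal hypersurfaces]{One-sided stable minimal hypersurfaces exist in Euclidean spaces of high dimension}
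\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 53E10}
\keywords{stable Bernstein problem, one-sided minimal hypersurface, self-shrinker, gluing, cylindrical slices}

\begin{document}

\begin{abstract}
We prove that $\R^n$ contains a complete, properly immersed, one-sided stable minimal hypersurface for every sufficiently large $n$. Hence the theorem of Antonio Ros, which excludes such surfaces in $\R^3$, does not extend to all dimensions. The examples have finite topology and Euclidean volume growth. Their slices by the cylinders $\{(x,y)\in\R^4\times\R^{n-4}:|y|=r\}$ are modelled on a closed nonorientable self-shrinker in $\R^4$, which we construct by joining three concentric spheres in a cycle. We also obtain stable minimal hypercones with smooth one-sided links, and show that every closed self-shrinker which is nondegenerate modulo a finite group gives rise to stable minimal hypersurfaces in all high dimensions.
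\end{abstract}

\maketitle

\section{Introduction}

A complete, connected, \emph{two-sided} stable minimal hypersurface in $\R^n$ is a hyperplane when $n\leq7$. This is due to do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov for $n=3$ \cite{dCP,FCS,Pog}, and to Chodosh--Li, Chodosh--Li--Minter--Stryker, Mazet and Hong--Li--Wang for $n=4,5,6,7$ \cite{CL,CLMS,Maz,HLW}. For $n\geq8$ there are nonflat examples \cite{BDG,HS}. Much less is known about \emph{one-sided} hypersurfaces, whose normal bundle is nontrivial. Following work of Ross on surfaces of finite total curvature \cite{Ross}, Ros proved that $\R^3$ contains no complete one-sided stable minimal surface \cite{Ros}. To our knowledge, it has remained open whether the same is true in every dimension. We answer this question in Theorem~\ref{thm:main}.

\begin{question}\label{q:main}
Does some $\R^n$ contain a complete, immersed, one-sided stable minimal hypersurface?
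\end{question}

The usual sources of stable hypersurfaces give no candidates. Properly embedded hypersurfaces of $\R^n$ are two-sided, and this includes smooth minimisers modulo two. A nowhere vanishing Jacobi field trivialises the normal bundle. The product of a complete one-sided minimal surface in $\R^3$ with a Euclidean space is unstable, by Ros's theorem.

Nevertheless, the answer is yes for all large $n$. Our examples are diffeomorphic to $\Sigma\times\R^{n-4}$, where $\Sigma$ is a closed self-shrinker in $\R^4$. It consists of three nearby concentric spheres, each joined to the other two by small catenoidal necks. Passing through a neck exchanges the outward and inward normals, so a loop which visits all three spheres reverses the normal.

Stability is preserved by taking the product with a line. It follows that there is a finite critical dimension $n_*\geq4$ such that $\R^n$ contains a complete one-sided stable minimal hypersurface exactly when $n\geq n_*$. Our proof gives no explicit bound for $n_*$. In particular, it does not decide whether there are examples with $4\leq n\leq7$.

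\section{Organisation and main results}

In Theorem~\ref{thm:main} we construct, for all large $n$, a proper minimal immersion $M=\Sigma\times\R^{n-4}\to\R^n$, with $\Sigma$ closed and nonorientable, such that
\begin{equation}\label{eq:stable}
 \int_M|A|^2|u|^2\leq\int_M|\nabla u|^2
\end{equation}
for every compactly supported normal field $u$. This is the definition of stability. The same theorem gives a stable minimal cone with link $\Sigma\times\Sph^{n-5}$.

The proof describes $M\subset\R^4\times\R^m$ through the level sets of the distance $|y|$ to $\R^4$. We take each slice to be the product of a hypersurface $\Sigma_s\subset\R^4$ with the sphere $|y|=s\sqrt{m-1}$. As $m\to\infty$, minimality of $M$ becomes the mean curvature flow of $\Sigma_s$, with time $-s^2/2$. If $\Sigma$ is a self-shrinker, then
\[
 \Sigma_s=\sqrt{1+s^2}\,\Sigma
\]
is a solution, and it is smooth across $y=0$. We correct it to an exact minimal hypersurface with estimates independent of $m$. The position vector $X$ then satisfies $|X|^2|A|^2\leq Cm$, whereas the constant in Hardy's inequality on $M$ is of order $m^2$. This proves \eqref{eq:stable} without any choice of normal. The argument applies to every closed self-shrinker which is nondegenerate modulo a finite group; see Theorem~\ref{thm:transfer}.

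Our second main result, Theorem~\ref{thm:shrinker}, supplies closed one-sided self-shrinkers in $\R^4$ with this nondegeneracy. The closest earlier work is that of Kapouleas--Zou \cite{KZ}, who obtain embedded self-shrinkers by joining two spheres with necks on a square lattice in the Clifford torus. We use their lattice for the outer two spheres and, as in Kapouleas's linearised doubling \cite{Kap}, we build the sheets from Green's functions. In the stackings of \cite{Wiy,SZ} only adjacent sheets are joined. The new features here are the odd cycle of sheets and a uniform bound for the inverse of the Jacobi operator. The construction is proved in full.

The principle that a parabolic equation is a limit of elliptic equations in many variables is also known; see \cite[Section~6]{Per} and \cite{Dav}. A Gaussian limit of this type, with a rotationally symmetric self-shrinker, appears in Zhang's construction of area-minimising hypercones \cite{Zha}, which generalises work of Lai and Wei.

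Section~\ref{sec:initial} defines the three-sheeted hypersurface and estimates its mean curvature. Section~\ref{sec:shrinker} inverts its Jacobi operator and proves Theorem~\ref{thm:shrinker}. Section~\ref{sec:slices} derives the equation for the cylindrical slices and solves its linear part. Section~\ref{sec:stability} proves Theorems~\ref{thm:transfer} and~\ref{thm:main}. Appendix~\ref{app:spheres} records a consequence for minimal hypersurfaces in spheres, and Appendix~\ref{app:catenoid} recalls the bounded Jacobi fields of the catenoid.

\section{Three spheres and their necks}\label{sec:initial}

All hypersurfaces are immersed. Given a local unit normal $\nu$, we set $A=\nabla\nu$ and $H=\operatorname{tr}A$. We write normal fields as $u\nu$ and call $u$ a \emph{section}; like $H$, it changes sign with $\nu$. The derivative of $H$ under a normal variation is $-J$, where
\[
 J=\Delta+|A|^2+\Ric(\nu,\nu).
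\]
If a group acts by isometries, a section is \emph{invariant} when the field $u\nu$ is.

We work in a smooth warped product $W=(-t_0,t_0)\times\Sph^3$ with
\begin{equation}\label{eq:warped}
 g=dt^2+a(t)^2g_{\Sph^3},\qquad a(0)=1,\quad a'(0)=0,\quad
 \kappa:=-3a''(0)\in(0,8).
\end{equation}
The slice $t=0$ is totally geodesic, with Jacobi operator $J_0=\Delta_{\Sph^3}+\kappa$. The model for the necks is the catenoid $\{(\pm f(|\xi|),\xi):|\xi|\geq1\}\subset\R\times\R^3$, where
\begin{equation}\label{eq:catenoid}
 f(r)=\int_1^r\frac{d\tau}{\sqrt{\tau^4-1}}=h-\frac1r+O(r^{-5}),
 \qquad h:=f(\infty).
\end{equation}
This expansion can be differentiated.

\subsection{The positions and sizes of the necks}

Let $k$ be a large even integer. In this section and the next, constants are independent of $k$, and $o(1)$ refers to $k\to\infty$. Let $G\subset O(4)$ be the finite group acting on $\Sph^3\subset\C^2$, and hence on $W$, with generators
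\[
 (z,w)\mapsto(e^{2\pi i/k}z,w),\qquad
 (z,w)\mapsto(\overline z,w),\qquad (z,w)\mapsto(w,z).
\]
It contains $-\mathrm{Id}$. Consider the orbits
\[
 \cO_0=G\cdot\tfrac1{\sqrt2}(1,1),\qquad
 \cO_+=G\cdot(1,0),\qquad \cO_-=G\cdot(e^{i\pi/k},0).
\]
The first is a lattice of $k^2$ points on the Clifford torus $T=\{|z|=|w|\}$. The other two have $2k$ points each and lie on the circles $zw=0$.

At each of these points, a subgroup of the stabiliser acts on the tangent space with no nonzero fixed vector, by a representation independent of $k$. At $(1,1)/\sqrt2$ take the group generated by the two conjugations and the swap. At $(\zeta,0)$, with $\zeta\in\{1,e^{i\pi/k}\}$, take $(z,w)\mapsto(\zeta^2\overline z,-w)$.

Let $\Gamma(x,y)$ be the Green function of $J_0$, taken on the orthogonal complement of its kernel. That kernel is nonzero only if $\kappa=3$, when it consists of odd functions. Thus $\Gamma$ inverts $J_0$ on $G$-invariant data, and
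\[
 \Gamma(x,y)=-\frac1{4\pi\dist(x,y)}+O(1),\qquad
 |\nabla_y\Gamma(x,y)|\leq\frac C{\dist(x,y)^2}.
\]
Let $\Phi(x)$ be the average of $\Gamma(x,\cdot)$ over $T$. This Lipschitz function has a constant value $\Phi_T$ on $T$ and satisfies $J_0\Phi=0$ elsewhere. Each component of $\Sph^3\setminus T$ has first Dirichlet eigenvalue $8>\kappa$, with eigenfunction $|z|^2-|w|^2$. By the maximum principle, $\Phi$ has everywhere the sign of $\Phi_T$. Since $\kappa\int\Phi=1$, it is positive. Set
\begin{equation}\label{eq:rho}
 \varphi=\frac{\Phi}{\Phi_T},\qquad
 \rho=\frac{h}{4\pi\Phi_Tk^2},
 \qquad\text{so that}\qquad 4\pi\rho k^2\Phi=h\varphi.
\end{equation}

There will be three sheets, labelled by $j\in\{-1,0,1\}$, at approximate heights $jh\rho\varphi$. The neck at $p$ joins an upper sheet $j_+$ to a lower sheet $j_-$, where
\[
 (j_+,j_-)=(1,-1)\text{ on }\cO_0,\qquad
 (1,0)\text{ on }\cO_+,\qquad(0,-1)\text{ on }\cO_-.
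\]
Put $\sigma_{p,j_\pm}=\pm1$, and define the central height $t_p$ and the radius $\rho_p$ of the neck by
\begin{equation}\label{eq:matching}
 t_p\pm h\rho_p=j_\pm h\rho\,\varphi(p).
\end{equation}
The ratio $\rho_p/\rho$ is positive and independent of $k$. It equals $1$ on $\cO_0$.

Let $\cP_j$ be the union of the two orbits whose necks are attached to sheet $j$. When working on that sheet, we write $d(x)=\dist(x,\cP_j)$ and choose a nearest point $p(x)\in\cP_j$. A prime on a sum means that $p(x)$ is omitted.

\begin{lemma}\label{lem:sums}
For each $j$ and each orbit $\cO\subset\cP_j$, uniformly in $x\in\Sph^3$,
\[
 \frac1{k^2}\sideset{}{'}\sum_{p\in\cO}\frac1{\dist(x,p)}\leq C,
 \qquad
 \frac1{k^2}\sideset{}{'}\sum_{p\in\cO}\Gamma(x,p)=
 \begin{cases}\Phi(x)+o(1),&\cO=\cO_0,\\ o(1),&\cO=\cO_\pm.\end{cases}
\]
\end{lemma}

\begin{proof}
The points of $\cP_j$ are $c/k$-separated, so each point in the sums is at distance at least $c/(2k)$ from $x$. A ball of radius $r$ contains at most $C(1+kr)^2$ of them. Summing over dyadic annuli, we see that the points within distance $r$ of $x$ contribute at most $Cr$ to either expression. This proves the first assertion. It also allows us to replace $\Gamma$ by a continuous truncation, with an arbitrarily small uniform error in the sums and in $\Phi$. Finally, $k^{-2}$ times the counting measure converges to the normalised area measure of $T$ for $\cO_0$, and to zero for $\cO_\pm$.
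\end{proof}

\subsection{The initial hypersurface}

Define
\[
 u_j=4\pi\sum_{p\in\cP_j}\sigma_{p,j}\,\rho_p^2\,\Gamma(\cdot,p),
\]
so that $J_0u_j=0$ away from $\cP_j$. By Lemma~\ref{lem:sums} and \eqref{eq:rho}, there is a sequence $\delta=\delta_k\to0$, which we choose with $\delta\geq1/k$, such that
\begin{equation}\label{eq:uj}
 \left|u_j(x)-jh\rho\,\varphi(x)+\frac{\sigma_{p,j}\rho_p^2}{d(x)}\right|
 \leq\delta\rho,\qquad p=p(x).
\end{equation}
Put $\Lambda=\delta^{-1/5}$. Then $\Lambda\to\infty$ and $\Lambda\rho=o(1/k)$. Fix a smooth cutoff $\chi$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. On the complement of the balls $B_{\rho_p}(p)$, $p\in\cP_j$, set
\[
 U_j=\chi\Bigl(\frac d{\Lambda\rho}\Bigr)u_j
 +\Bigl(1-\chi\Bigl(\frac d{\Lambda\rho}\Bigr)\Bigr)
 \Bigl(t_p+\sigma_{p,j}\rho_pf(d/\rho_p)\Bigr),\qquad p=p(x).
\]
In normal coordinates at $p$, the graphs $t=U_{j_+}$ and $t=U_{j_-}$ over $\{d\leq\Lambda\rho\}$ are the two halves of a piece of catenoid. Gluing the three graphs along these waists gives a smooth, closed, connected, $G$-equivariant immersed hypersurface $S_k\to W$. The function $d$ is well defined on it and satisfies $d\geq c\rho$.

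\begin{lemma}\label{lem:topology}
The hypersurface $S_k$ is one-sided and nonorientable. Its fundamental group is free of rank $k^2+4k-2$.
\end{lemma}

\begin{proof}
A global unit normal would point upwards or downwards on the whole of each sheet. On a catenoid it points upwards on exactly one half. Any two sheets are joined by a neck, so the three choices would be pairwise different, which is impossible. Since $W$ is orientable, $S_k$ is nonorientable. The sheets and waists are simply connected, so $\pi_1(S_k)$ is the fundamental group of a connected graph with three vertices and $k^2+4k$ edges.
\end{proof}

We write $F=O_*(E)$ if $d^l|\nabla^lF|\leq C_lE$ for every $l\geq0$. On the annulus $\Lambda\rho/2\leq d\leq4\Lambda\rho$ about $p$, consider
\[
 F=u_j-t_p-\sigma_{p,j}\bigl(h\rho_p-\rho_p^2/d\bigr).
\]
Since $\varphi$ is Lipschitz, \eqref{eq:matching} and \eqref{eq:uj} give $|F|\leq C\delta\rho$. Moreover $J_0F=O_*(\rho)$, because $J_0(1/d)=O_*(1/d)$. Interior elliptic estimates and \eqref{eq:catenoid} yield
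\begin{equation}\label{eq:mismatch}
 u_j-t_p-\sigma_{p,j}\rho_pf(d/\rho_p)=O_*(\delta\rho)
 \qquad\text{for }\Lambda\rho\leq d\leq2\Lambda\rho.
\end{equation}
Put $\eta=\delta+d+\rho/d$ and $R_0=2\max_p\rho_p/\rho$. If $d(x)\geq\Lambda\rho$, then \eqref{eq:uj} bounds the oscillation of $u_j$ on $B_{d(x)/2}(x)$ by $C\rho\eta(x)$. Apply interior estimates to $u_j-u_j(x)$ on that ball, and use \eqref{eq:catenoid} and \eqref{eq:mismatch} near the necks. We obtain
\begin{equation}\label{eq:Uj}
 U_j=O_*(\rho),\qquad \nabla U_j=O_*(\rho\eta/d)
 \qquad\text{for }d\geq R_0\rho.
\end{equation}
In particular, $A=O_*(\rho/d^2)$ on all of $S_k$, with derivatives taken intrinsically.

For a small fixed $c$, the intrinsic balls $B_x\subset S_k$ with centre $x$ and radius $cd(x)$ therefore have uniformly bounded geometry in the metric $d(x)^{-2}g$. Taking H\"older norms in that metric, define
\[
 \|u\|_2=\sup_x\|u\|_{C^{2,1/2}(B_x)},\qquad
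 \|u\|_0=\sup_x\frac{\|u\|_{C^{0,1/2}(B_x)}}{\omega(x)},\qquad
 \omega=1+\frac{\rho^2}{d^4}.
\]
Let $\cH(u)$ denote the mean curvature of the graph $\exp(u\nu)$, regarded as a section on $S_k$.

\begin{lemma}\label{lem:errors}
For large $k$ the following estimates hold.
\begin{enumerate}
\item On each sheet, with its upward normal, $|Ju-J_0u|\leq C(\delta+\rho/d)\,\omega\,\|u\|_2$ where $d\geq R_0\rho$.
\item $\|\cH(0)\|_0\leq C\rho/\Lambda$.
\item If $\|u\|_2\leq c\rho$, then $\|D\cH(u)v+Jv\|_0\leq C\rho^{-1}\|u\|_2\|v\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\rho/d^2\leq\omega$, $\rho\leq C\delta$ and $\eta^2\leq C(\delta+\rho/d+d^2)$. Hence
\begin{equation}\label{eq:E}
 E:=\rho+\frac{\rho^2}{d^2}+\frac{\rho^2\eta^2}{d^4}
 \leq C\Bigl(\delta+\frac\rho d\Bigr)\omega.
\end{equation}
By \eqref{eq:Uj}, the induced metric $a(U_j)^2g_{\Sph^3}+dU_j^2$ differs from $g_{\Sph^3}$ by $O_*(\rho^2+\rho^2\eta^2/d^2)$. Also $|A|^2\leq C(\rho^2+\rho^2\eta^2/d^4)$ and $|\Ric(\nu,\nu)-\kappa|\leq C(\rho+\rho^2/d^2)$. Thus $|Ju-J_0u|\leq CE\|u\|_2$, which proves (1).

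For a graph $t=U$, put $a=a(U)$ and $\Theta=(1+a^{-2}|\nabla U|^2)^{1/2}$. Varying the volume $\int a^3\Theta$ gives
\[
 a^3H=3a^2a'\Theta-\frac{a'|\nabla U|^2}\Theta
 -\Div\Bigl(\frac{a\nabla U}\Theta\Bigr).
\]
So $H+J_0U$ is a sum of terms of the types
\[
 U^2,\qquad U^2\nabla^2U,\qquad U(\nabla U)^2,\qquad(\nabla U)^2\nabla^2U,
\]
with coefficients smooth in $(U,\nabla U)$. Where $d\geq2\Lambda\rho$ we have $J_0U_j=0$, and therefore $H=O_*(\rho E)=O_*(\rho\omega/\Lambda)$.

Where $d\leq2\Lambda\rho$, use $t$ and normal coordinates at $p$. The rescaled ambient metric differs from the Euclidean one by $O(d^2)$ in every $C^l$ norm. Together with \eqref{eq:mismatch}, this gives $H=O_*(d+\delta\rho/d^2)$. Since $\rho\omega\geq\rho^3/d^4$,
\[
 \frac{d+\delta\rho/d^2}{\rho\omega}
 \leq C(\Lambda^5\rho^2+\delta\Lambda^2)\leq\frac C\Lambda.
\]
This proves (2).

For (3), rescale by $d=d(x)$ and take Fermi coordinates over $B_x$, with normal coordinate $\tau$. The rescaled second fundamental form is $O(\rho/d)$ and the rescaled ambient curvature is $O(d^2)$, with all their derivatives. For $|\tau|\leq c$, the metric thus differs from the product $d\tau^2+g_{B_x}$ by $O(\rho/d+d^2)$ in every $C^l$ norm. In a product metric the mean curvature operator is odd, so its second derivative vanishes at zero. As $\|u\|_2/d\leq c\rho/d$, the second derivative of the rescaled operator is $O(\rho/d+d^2)$ on the segment from $0$ to $u/d$. Scaling back,
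\[
 \|D\cH(u)v+Jv\|_{C^{0,1/2}(B_x)}
 \leq\frac C{d^3}\Bigl(\frac\rho d+d^2\Bigr)\|u\|_2\|v\|_2
 \leq\frac{C\omega}\rho\|u\|_2\|v\|_2.\qedhere
\]
\end{proof}

\section{The one-sided self-shrinkers}\label{sec:shrinker}

We first show that $S_k$ has no invariant approximate Jacobi fields.

\begin{proposition}\label{prop:inverse}
For large even $k$, every $G$-invariant section on $S_k$ satisfies $\|u\|_2\leq C\|Ju\|_0$.
\end{proposition}

\begin{proof}
Since $d^2\omega\leq C$, Schauder estimates give $\|u\|_2\leq C(\sup|u|+\|Ju\|_0)$. If the proposition fails, there are invariant sections $u=u_k$, along a sequence $k\to\infty$, with
\[
 \sup|u|=1,\qquad\|Ju\|_0\to0,\qquad\|u\|_2\leq C.
\]

\smallskip\noindent\emph{Step 1. Limits on the necks.}
Choose a point $p$ in each of the three orbits, and dilate about $(t_p,p)$ by $1/\rho_p$. Along a subsequence, $u$ converges in $C^2_{\mathrm{loc}}$ to a bounded Jacobi field $\psi_p$ on the catenoid. It is invariant under a subgroup of $O(3)$ with no nonzero fixed vector. By Lemma~\ref{lem:catenoid}, it is the normal part of $\alpha_p\partial_t+\beta_p(t,\xi)$, for constants $\alpha_p,\beta_p$. We use the same constants on the whole orbit of $p$, and call them $\alpha_0,\beta_0$ on $\cO_0$. On the half $t=\sigma f(r)$, with the upward normal,
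\begin{equation}\label{eq:psi}
 \psi_p=\bigl(\alpha_p+\sigma\beta_p(f-rf')\bigr)\sqrt{1-r^{-4}}
 =\alpha_p+\sigma h\beta_p-\frac{2\sigma\beta_p}r+O(r^{-4}).
\end{equation}

\smallskip\noindent\emph{Step 2. Representation on a sheet.}
Fix a sheet $j$ and a large number $R$. Let $\chi_R$ equal $\chi(d/(R\rho_p))$ near each $p\in\cP_j$, and $1$ elsewhere. Then $\chi_Ru$ extends by zero to an invariant function on $\Sph^3$, and
\[
 J_0(\chi_Ru)=\chi_RJ_0u+\sum_{p\in\cP_j}F_p,
\]
where $F_p$ is the part of $2\nabla\chi_R\cdot\nabla u+u\Delta\chi_R$ supported near $p$. Below, constants in $O(\cdot)$ are independent of $R$, while $o(1)$ is taken with $R$ fixed.

Lemma~\ref{lem:errors}(1) gives $|\chi_RJ_0u|\leq(C/R+o(1))\omega$. Furthermore,
\[
 \int_{\Sph^3\setminus B_{\rho_p}(p)}
 \frac{\rho^2\,dy}{\dist(y,p)^4\dist(x,y)}
 \leq\frac{C\rho}{\rho+\dist(x,p)}.
\]
By Lemma~\ref{lem:sums}, the sum of the right-hand sides over $p$ is bounded. The Green potential of $\chi_RJ_0u$ is therefore $O(1/R)+o(1)$, uniformly.

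Write $\sigma=\sigma_{p,j}$. By \eqref{eq:psi}, the rescaled function $\rho_p^2F_p$ converges uniformly to
\begin{equation}\label{eq:Flimit}
 \Delta_{\R^3}\Bigl[\chi(r/R)\Bigl(\alpha_p+\sigma h\beta_p-\frac{2\sigma\beta_p}r\Bigr)\Bigr]
 +O(R^{-6}),
\end{equation}
both terms being supported in $R\leq r\leq2R$. The first term has integral $8\pi\sigma\beta_p$. Its Newtonian potential is the function in square brackets minus its limit at infinity. Consequently,
\begin{align}
 \int F_p&=\rho_p\bigl(8\pi\sigma\beta_p+O(1/R)+o(1)\bigr),\label{eq:mass}\\
 \int\Gamma(p,y)F_p(y)\,dy&=-\alpha_p-\sigma h\beta_p+O(1/R)+o(1).\label{eq:self}
\end{align}

If $p\neq p(x)$, replacing $\Gamma(x,y)$ by $\Gamma(x,p)$ in the potential of $F_p$ makes an error of at most $C(R)\rho^2/\dist(x,p)^2$. These errors sum to $o(1)$, by Lemma~\ref{lem:sums} and the bound $\rho/\dist(x,p)\leq C/k$. Recall that $\sigma_{p,j}=j$ on $\cO_0$ for $j=\pm1$, and that no neck of $\cO_0$ is attached to sheet $0$. From Lemma~\ref{lem:sums}, \eqref{eq:rho} and \eqref{eq:mass} we conclude that, uniformly in $x$,
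\begin{equation}\label{eq:representation}
 (\chi_Ru)(x)=2jh\beta_0\,\varphi(x)
 +\int\Gamma(x,y)F_{p(x)}(y)\,dy+O(1/R)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3. The limits vanish.}
At $x=p\in\cP_j$ the left-hand side of \eqref{eq:representation} is zero. Insert \eqref{eq:self}, let $k\to\infty$, and then let $R\to\infty$. We find
\[
 \alpha_p+\sigma_{p,j}h\beta_p=2jh\beta_0\,\varphi(p).
\]
For $p\in\cO_0$ the two equations read $\alpha_0\pm h\beta_0=\pm2h\beta_0$, so $\alpha_0=\beta_0=0$. On the other orbits they now read $\alpha_p\pm h\beta_p=0$. Thus every $\psi_p$ is zero.

For fixed $R$, it follows that $u\to0$ uniformly on the regions $d\leq2R\rho_p$, and that $\rho_p^2F_p\to0$ uniformly. The integral in \eqref{eq:representation} is then $o(1)$. Hence $\sup|u|\leq C/R+o(1)$, a contradiction for large $R$.
\end{proof}

\begin{proposition}\label{prop:gluing}
Let $W$ satisfy \eqref{eq:warped}. For every large even $k$, there is a $G$-equivariant minimal immersion of $S_k$ into $W$ with no nonzero $G$-invariant Jacobi field.
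\end{proposition}

\begin{proof}
The operator $J$ is elliptic and self-adjoint, and commutes with $G$. By Proposition~\ref{prop:inverse}, it has a uniformly bounded inverse on invariant sections. By Lemma~\ref{lem:errors}(2) and (3), the map
\[
 u\longmapsto J^{-1}\bigl(\cH(u)+Ju\bigr)
\]
sends $0$ to a section of norm at most $C\rho/\Lambda$, and has Lipschitz constant at most $C\Lambda^{-1/2}$ on the ball $\|u\|_2\leq\rho\Lambda^{-1/2}$. For large $k$ it has a fixed point $u$ in that ball. Then $\cH(u)=0$, and $u$ is smooth by elliptic regularity.

By Lemma~\ref{lem:errors}(3), $D\cH(u)$ is still invertible on invariant sections. Since the graph is minimal, $D\cH(u)v=-J_u(\theta v)$. Here $J_u$ is the Jacobi operator of the graph, and $\theta>0$ is the cosine of the angle between its normal and the normal geodesics from $S_k$. So $J_u$ has no invariant kernel.
\end{proof}

A closed hypersurface $x:\Sigma^N\to\R^{N+1}$ is a \emph{self-shrinker} if $H=\langle x,\nu\rangle$. The linearisation of $H-\langle x,\nu\rangle$ is $-L$, where
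\[
 L=\Delta-\langle x,\nabla\,\cdot\,\rangle+|A|^2+1.
\]
Suppose that a finite group $G$ acts on $\Sigma$ and orthogonally on $\R^{N+1}$, and that $x$ is equivariant. We call $\Sigma$ \emph{$G$-nondegenerate} if $L$ is injective on $G$-invariant sections.

\begin{theorem}\label{thm:shrinker}
For every large even $k$, there is a closed, connected, nonorientable, $G$-nondegenerate self-shrinker $\Sigma\to\R^4$ whose fundamental group is free of rank $k^2+4k-2$.
\end{theorem}

\begin{proof}
The mean curvature of a hypersurface in $(\R^4,e^{-|x|^2/3}g_{\mathrm{Euc}})$ is $e^{|x|^2/6}(H-\langle x,\nu\rangle)$. So the minimal hypersurfaces of this metric are the self-shrinkers, and their Jacobi fields correspond to the kernel of $L$. With $r=|x|$, the metric is a warped product with $dt=e^{-r^2/6}dr$ and $a=re^{-r^2/6}$. Differentiating in $t$ gives
\[
 a'=1-\frac{r^2}3,\qquad aa''=-\frac{2r^2}3.
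\]
Put $t=0$ at $r=\sqrt3$ and multiply the metric by a constant so that $a(0)=1$. This does not change $aa''$, so \eqref{eq:warped} holds with $\kappa=6$. Apply Proposition~\ref{prop:gluing} and Lemma~\ref{lem:topology}.
\end{proof}

\section{The equation for the cylindrical slices}\label{sec:slices}

From now on we fix a closed $G$-nondegenerate self-shrinker $x:\Sigma^N\to\R^{N+1}$, of any dimension $N\geq1$. Constants may depend on $\Sigma$, but not on the large integer $m$. For $y\in\R^m$, put
\[
 \eps=\frac1{m-1},\qquad s=\sqrt\eps\,|y|,\qquad\lambda=\sqrt{1+s^2}.
\]

\begin{lemma}\label{lem:slices}
Let $Z(\cdot,s):\Sigma\to\R^{N+1}$ be a $C^2$ family of immersions, with local unit normal $\bn$, second fundamental form $A$ and mean curvature $H$. Write $Z_s=V\bn+\tau$ with $\tau$ tangential, and set
\[
 K=\langle Z_{ss},\bn\rangle-2\langle\partial_\tau Z_s,\bn\rangle-A(\tau,\tau).
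\]
Away from $y=0$, the immersion $X(p,y)=(Z(p,s),y)$ is minimal if and only if
\begin{equation}\label{eq:slices}
 H=\frac Vs+\frac{\eps K}{1+\eps V^2}.
\end{equation}
Its second fundamental form satisfies
\begin{equation}\label{eq:AX}
 |A_X|^2\leq|A|^2+2\eps|\nabla V|^2+\eps^2K^2+\eps\,\frac{V^2}{s^2}.
\end{equation}
\end{lemma}

\begin{proof}
Both assertions involve only the $2$-jet of $Z$ at a point, so we may assume that $Z$ is smooth. Let $b(\cdot,s)$ be the local signed distance to $Z(\cdot,s)$, with $\nabla b=\bn$. Since $|\nabla b|=1$, the vector $\nabla b_s$ is tangential. Differentiating $b(Z,s)=0$ gives
\[
 b_s=-V,\qquad\nabla b_s=-\nabla V,\qquad
 b_{ss}=-\langle Z_{ss},\bn\rangle+2\partial_\tau V-A(\tau,\tau)=-K.
\]
Locally, $X$ is the zero set of $b$, viewed as a function on $\R^{N+1}\times\R^m$. Its gradient is $(\bn,\sqrt\eps\,b_s\,y/|y|)$. Its Hessian has the blocks $A$, $\sqrt\eps\,\nabla b_s$ and $\eps b_{ss}$ on $\R^{N+1}\oplus\R y$, and the eigenvalue $\eps b_s/s$ in the remaining $m-1$ directions. This proves \eqref{eq:AX}. The trace of the Hessian on the orthogonal complement of the gradient is
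\[
 H+\frac{b_s}s+\eps b_{ss}-\frac{\eps^2b_s^2b_{ss}}{1+\eps b_s^2},
\]
which gives \eqref{eq:slices}.
\end{proof}

For a $C^2$ function $v$ of $s\in[0,\infty)$ with $v_s(0)=0$, define
\[
 q=q(v)=\frac{\lambda^2v_s}s,\qquad
 Bv=q+\eps\lambda^2v_{ss}=\lambda^2\Delta_yv.
\]
Both are continuous at $s=0$, where $Bv=(1+\eps)q$. The linear part of \eqref{eq:slices} will be $B+L$. We need a right inverse which recovers two derivatives on $\Sigma$ in a supremum norm in $s$. As in the maximal regularity theory of Da Prato--Grisvard \cite{DPG}, this is possible in real interpolation spaces.

Let $|\cdot|_\gamma$ denote the norm of the Besov space $B^\gamma_{2,\infty}(\Sigma)$, $\gamma>0$. We use the following standard facts \cite{BL,Tri}. This space is $(L^2,H^{2l})_{\gamma/(2l),\infty}$ whenever $2l>\gamma$, and it embeds in $H^{\gamma'}$ for $\gamma'<\gamma$. Differentiation maps $B^{\gamma+1}_{2,\infty}$ boundedly to $B^\gamma_{2,\infty}$. For $\gamma>N/2$, the space is a Banach algebra of continuous functions.

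The operator $L$ is self-adjoint on invariant sections in $L^2(e^{-|x|^2/2})$. Let $\Pi_0$ be the spectral projection of $-L$ for $(-\infty,1)$, and let $\Pi_j$ be that for $[4^{j-1},4^j)$, $j\geq1$. Each has finite rank. Since the domain of $L^l$ is $H^{2l}$, the interpolation description gives the equivalence
\begin{equation}\label{eq:besov}
 |v|_\gamma\asymp\sup_{j\geq0}2^{j\gamma}\|\Pi_jv\|_{L^2}.
\end{equation}

Fix $\gamma=N+1$. Let $\cY$ be the space of continuous maps $F$ from $[0,\infty)$ to the invariant $L^2$ sections, and $\cX$ the space of $C^2$ maps $v$ with $v_s(0)=0$, for which the respective norms
\[
 \|F\|_\cY=\sup_s|F|_\gamma,\qquad
 \|v\|_\cX=\sup_s\bigl(|v|_{\gamma+2}+|q|_\gamma+|Bv|_\gamma
 +\sqrt\eps\,|\lambda v_s|_{\gamma+1}\bigr)
\]
are finite. Both are Banach spaces. By interpolation and Sobolev embedding, elements of $\cY$ are continuous sections on $\Sigma\times\R^m$, and elements of $\cX$ are $C^2$ sections.

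\begin{proposition}\label{prop:linear}
For large $m$, the operator $B+L:\cX\to\cY$ has a linear right inverse whose norm is bounded independently of $m$.
\end{proposition}

\begin{proof}
Assume $\eps\leq1/2$. On an eigensection of $L$ the equation is
\begin{equation}\label{eq:ode}
 Bv+\mu v=F,\qquad v_s(0)=0,
\end{equation}
where $\mu\neq0$ by nondegeneracy. It is equivalent to the Volterra equation
\[
 v_s(s)=\frac1\eps\int_0^s\Bigl(\frac ts\Bigr)^{1/\eps}
 \frac{F(t)-\mu v(t)}{1+t^2}\,dt,
\]
so it has a unique $C^2$ solution on $[0,\infty)$ for each value of $v(0)$.

\smallskip\noindent\emph{Step 1. A first-derivative bound.}
For $s>0$, direct computation gives
\begin{equation}\label{eq:Bq}
 Bv=\eps sq_s+\Bigl(1+\eps\,\frac{1-s^2}{1+s^2}\Bigr)q.
\end{equation}
At a maximum point of $|q|$ on $[0,S]$, either $s=0$ or $qq_s\geq0$. In both cases
\begin{equation}\label{eq:q}
 \sup_{[0,S]}|q|\leq2\sup_{[0,S]}|Bv|.
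\end{equation}
The same proof applies to functions with values in a Euclidean space.

\smallskip\noindent\emph{Step 2. Positive eigenvalues.}
There are finitely many $\mu>0$. For these we take the solution with $v(0)=0$, and put $\zeta=v+\eps s^2q/\lambda^2$. By \eqref{eq:Bq},
\[
 \frac{\lambda^2}s\,\zeta_s=Bv+\eps q
 =F-\mu\zeta+\eps\Bigl(1+\frac{\mu s^2}{\lambda^2}\Bigr)q,
 \qquad\zeta(0)=0.
\]
Evaluate at a maximum point of $|\zeta|$ on $[0,S]$. With suprema taken over $[0,S]$, this gives
\[
 \mu\sup|\zeta|\leq\sup|F|+\eps(1+\mu)\sup|q|.
\]
Also $|v|\leq|\zeta|+\eps|q|$, and $\sup|q|\leq2\sup|F|+2\mu\sup|v|$ by \eqref{eq:q}. For small $\eps$ we obtain $\sup|v|\leq C\sup|F|$, independently of $S$ and $\eps$.

\smallskip\noindent\emph{Step 3. Negative eigenvalues.}
If $\mu<0$, the homogeneous solution with $v(0)=1$ is increasing, so \eqref{eq:ode} can be solved with $v(S)=0$. The maximum principle gives $|v|\leq\sup|F|/|\mu|$ on $[0,S]$. Letting $S\to\infty$ along a sequence for which $v(0)$ converges, we obtain a bounded solution.

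Now let $v$ be any bounded solution of $Bv+Lv=F$ with values in a finite sum of eigenspaces on which $L\leq-\mu_0<0$. In the $L^2$ norm,
\[
 B\|v\|^2\geq2\mu_0\|v\|^2-2\|v\|\|F\|.
\]
We have $B\log\lambda\leq2$ and $\log\lambda\to\infty$. For $\eta>0$, the function $\|v\|^2-\eta\log\lambda$ therefore attains its maximum, and there $B\|v\|^2\leq2\eta$. Letting $\eta\to0$ yields
\begin{equation}\label{eq:block}
 \mu_0\sup_s\|v\|\leq\sup_s\|F\|.
\end{equation}
In particular, the bounded solution is unique and depends linearly on $F$.

\smallskip\noindent\emph{Step 4. Summation.}
Given $F\in\cY$, let $v_j$ be the solution just constructed for $\Pi_jF$, and put $a_j=\sup_s\|\Pi_jF\|$. Steps 2 and 3 give $\|v_j\|\leq C4^{-j}a_j$; for $j\geq1$ use \eqref{eq:block} with $\mu_0=4^{j-1}$. The equation and \eqref{eq:q} then give
\[
 \|Bv_j\|+\|q(v_j)\|+\eps\lambda^2\|\partial_s^2v_j\|\leq Ca_j.
\]
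Apply Taylor's formula between $s$ and $s+2^{-j}\sqrt\eps\,\lambda(s)$. Since $\lambda$ is increasing, the bounds for $v_j$ and $\partial_s^2v_j$ imply
\[
 \sqrt\eps\,\lambda\|\partial_sv_j\|\leq C2^{-j}a_j.
\]
By \eqref{eq:besov}, $a_j\leq C2^{-j\gamma}\|F\|_\cY$. Hence $v=\sum_jv_j$ converges in $C^2([0,\infty);L^2)$, solves the equation, and satisfies $\|v\|_\cX\leq C\|F\|_\cY$.
\end{proof}

\section{Existence and stability}\label{sec:stability}

We can now pass from self-shrinkers to stable minimal hypersurfaces. A cone is called stable if \eqref{eq:stable} holds for normal fields with compact support away from its vertex.

\begin{theorem}\label{thm:transfer}
Let $\Sigma^N\to\R^{N+1}$ be a closed $G$-nondegenerate self-shrinker, orientable or not. For every sufficiently large $m$, the space $\R^{N+1+m}$ contains
\begin{enumerate}
\item a smooth, complete, properly immersed stable minimal hypersurface $M\cong\Sigma\times\R^m$ with $\sup_{R\geq1}R^{-N-m}\operatorname{Vol}(M\cap B_R)<\infty$;
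\item a stable minimal hypercone whose link is a smooth immersion of $\Sigma\times\Sph^{m-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1. The nonlinear equation.}
For small $v\in\cX$, apply Lemma~\ref{lem:slices} to
\[
 Z=\lambda x_v,\qquad x_v=x+v\nu.
\]
Let $\bn$, $A_v$ and $H_v$ be the normal, second fundamental form and mean curvature of $x_v(\cdot,s)$, and put $\theta=\langle\nu,\bn\rangle$, which is close to $1$. Since $\lambda'=s/\lambda$ and $\lambda v_s=\lambda'q$, we have $Z_s=\lambda'(x_v+q\nu)$. Thus
\begin{equation}\label{eq:VK}
 V=\lambda'\bigl(\langle x_v,\bn\rangle+\theta q\bigr),\qquad
 \eps\lambda K=\theta(Bv-q)+\eps P,
\end{equation}
where, regarding the tangential part $\tau$ of $Z_s$ as a vector field on $x_v$,
\[
 P=\lambda\lambda''\langle x_v,\bn\rangle+2\lambda'^2\theta q
 -2\langle\partial_\tau(\lambda v_s\nu),\bn\rangle-A_v(\tau,\tau).
\]
Multiplying \eqref{eq:slices} by $\lambda/\theta$ turns it into
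\begin{equation}\label{eq:nonlinear}
 Bv+Lv=\mathcal Q(v)+\mathcal R(v),
\end{equation}
with
\[
 \mathcal Q(v)=\frac{H_v-\langle x_v,\bn\rangle}\theta+Lv,\qquad
 \mathcal R(v)=\eps\,\frac{V^2(Bv-q)-P/\theta}{1+\eps V^2}.
\]

\smallskip\noindent\emph{Step 2. Solution of the equation.}
The norm of $\cX$ controls
\[
 v,\quad\nabla v,\quad\nabla^2v,\quad q,\quad Bv,\quad
 \sqrt\eps\,\nabla(\lambda v_s)
\]
in the Banach algebra $B^\gamma_{2,\infty}$, uniformly in $s$. Since $P$ is affine in $\nabla(\lambda v_s)$, both $\mathcal Q$ and $\eps^{-1/2}\mathcal R$ are built from these quantities, fixed smooth tensors on $\Sigma$, and the numbers $\lambda',\lambda\lambda'',\sqrt\eps\in[0,1]$. The operations involved are sums, products, contractions, and inverses and square roots of elements close to the identity. So both are analytic maps from a fixed small ball of $\cX$ to $\cY$, with bounds independent of $m$. Moreover $\mathcal Q(0)=0$ and $D\mathcal Q(0)=0$, because $\Sigma$ is a self-shrinker and $-L$ is the linearised operator.

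On the ball $\|v\|_\cX\leq\eps^{1/4}$, the map $\mathcal Q+\mathcal R$ is therefore bounded by $C\eps^{1/2}$ and has Lipschitz constant at most $C\eps^{1/4}$. For large $m$, Proposition~\ref{prop:linear} and the contraction principle give a solution of \eqref{eq:nonlinear} in that ball.

The immersion $X=(\lambda x_v,y)$ of $M=\Sigma\times\R^m$ is $C^2$. It is minimal where $y\neq0$, hence everywhere, and it is smooth by elliptic regularity. It is proper because $\Sigma$ is compact, and so it is complete. Its volume element is at most $C\lambda^N\,d\mathrm{vol}_\Sigma\,dy$. Integrating over $|y|\leq R$ gives the volume bound.

\smallskip\noindent\emph{Step 3. Stability.}
By \eqref{eq:VK} and the bound for $\|v\|_\cX$, each of the four terms on the right of \eqref{eq:AX} is at most $C/\lambda^2$. Put $\varrho^2=1+|X|^2$. Then $\varrho^2\leq C\lambda^2+(m-1)s^2\leq Cm\lambda^2$, and so
\begin{equation}\label{eq:decay}
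 |A_X|^2\leq\frac{C_1m}{\varrho^2},
\end{equation}
with $C_1$ independent of $m$.

We compare this with Hardy's inequality on a minimal submanifold \cite{Car}, whose short proof applies to sections. Minimality gives
\[
 \Div_M\Bigl(\frac{X^\top}{\varrho^2}\Bigr)
 =\frac{N+m}{\varrho^2}-\frac{2|X^\top|^2}{\varrho^4}
 \geq\frac{N+m-2}{\varrho^2}.
\]
If $u$ is a compactly supported section, not necessarily invariant under any group, then $u^2$ is a function on $M$. Multiplying by it and integrating by parts, we get $(N+m-2)\int u^2/\varrho^2\leq2\int|u||\nabla u|/\varrho$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hardy}
 \frac{(N+m-2)^2}4\int_M\frac{u^2}{\varrho^2}\leq\int_M|\nabla u|^2.
\end{equation}
As soon as $(N+m-2)^2\geq4C_1m$, inequalities \eqref{eq:decay} and \eqref{eq:hardy} give \eqref{eq:stable}. This proves (1).

\smallskip\noindent\emph{Step 4. The cone.}
Take $Z=sx_v$ for $s>0$, with $v$ independent of $s$. The computation of Step 1 applies with $\lambda$ replaced by $s$ and $q=Bv=0$. It gives $Lv=\mathcal Q(v)+\mathcal R(v)$, where now $\lambda'=1$ and $\lambda''=0$. By nondegeneracy and \eqref{eq:besov}, $L$ is an isomorphism from the invariant sections in $B^{\gamma+2}_{2,\infty}$ to those in $B^\gamma_{2,\infty}$. The contraction of Step 2 therefore gives a solution, and
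\[
 X(p,y)=\bigl(\sqrt\eps\,|y|\,x_v(p),y\bigr),\qquad y\neq0,
\]
is a smooth minimal cone with link $\Sigma\times\Sph^{m-1}$. Step 3 applies with $\lambda=s$ and $\varrho=|X|$, and shows that it is stable.
\end{proof}

Our main result, which answers Question~\ref{q:main}, follows.

\begin{theorem}\label{thm:main}
There are a closed, connected, nonorientable three-manifold $\Sigma$ and an integer $n_0$ with the following property. For every $n\geq n_0$, there is a complete, properly immersed, one-sided stable minimal hypersurface in $\R^n$ which is diffeomorphic to $\Sigma\times\R^{n-4}$ and has Euclidean volume growth. There is also a stable minimal hypercone in $\R^n$ whose link is a smooth one-sided immersion of $\Sigma\times\Sph^{n-5}$.
\end{theorem}

\begin{proof}
Fix one self-shrinker from Theorem~\ref{thm:shrinker}, and apply Theorem~\ref{thm:transfer} with $N=3$ and $m=n-4$. The two products are nonorientable, and a nonorientable hypersurface of an orientable manifold is one-sided.
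\end{proof}

\begin{remark}
The number of necks is fixed before $m$ is chosen. The self-shrinker is highly unstable, but its geometry enters the stability estimate only through the constant $C_1$ in \eqref{eq:decay}. Neither this constant nor the admissible values of $k$ have been made explicit, and so neither has $n_0$.
\end{remark}

\appendix

\section{One-sided minimal hypersurfaces in every sphere}\label{app:spheres}

Lawson constructed closed nonorientable minimal surfaces in $\Sph^3$ \cite{Law}. Proposition~\ref{prop:gluing} gives an analogue in each higher dimension. It is not used in the proofs above.

\begin{proposition}
For every $n\geq4$, the round sphere $\Sph^n$ contains closed, connected, immersed one-sided minimal hypersurfaces of infinitely many homotopy types.
\end{proposition}

\begin{proof}
For $n=4$, take $a(t)=\cos t$, so that $\kappa=3$. For $n\geq5$, write $\Sph^n\subset\R^4\times\R^{n-3}$, with $|x|=\sin\phi$ and $|y|=\cos\phi$. By the reduction of Hsiang--Lawson \cite{HL}, an $O(n-3)$-invariant hypersurface in $\{y\neq0\}$ is minimal exactly when its three-dimensional quotient is minimal for
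\[
 (\cos\phi)^{2b}\bigl(d\phi^2+\sin^2\phi\,g_{\Sph^3}\bigr),
 \qquad b=\frac{n-4}3.
\]
Here $a=\sin\phi\,(\cos\phi)^b$, and its derivative in arclength is $a'=\cos\phi\,(1-b\tan^2\phi)$. Where $a'=0$ we have $aa''=-2$. After scaling, \eqref{eq:warped} holds with $\kappa=6$. Proposition~\ref{prop:gluing} thus gives minimal immersions of $S_k$ in $\Sph^4$, and of $S_k\times\Sph^{n-4}$ in $\Sph^n$, for all large even $k$. Lemma~\ref{lem:topology} completes the proof.
\end{proof}

\section{Bounded Jacobi fields on the catenoid}\label{app:catenoid}

The following fact is standard. We include the argument by separation of variables.

\begin{lemma}\label{lem:catenoid}
Let $\psi$ be a bounded Jacobi field on the catenoid in $\R\times\R^3$. Suppose that it is invariant under a subgroup of $O(3)$ with no nonzero fixed vector. Then $\psi$ is a linear combination of the normal parts of $\partial_t$ and of the position vector.
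\end{lemma}

\begin{proof}
Use the normal pointing away from the axis, which is preserved by $O(3)$, and expand $\psi$ in spherical harmonics. A coefficient $\psi_l$ of degree $l$ is a bounded function on the profile curve. It satisfies $J\psi_l=l(l+1)r^{-2}\psi_l$, where $r=|\xi|$.

For $l=0$ this second-order equation has the two stated solutions, which are independent. The component of degree $1$ vanishes by invariance. Horizontal translations show that $\phi=r^{-2}>0$ solves the equation with $l=1$.

Let $l\geq2$. On each end, $r=\infty$ is a regular singular point with exponents $l$ and $-l-1$. Hence $\psi_l=O(r^{-l-1})$, and $\psi_l/\phi$ tends to zero on both ends. Since
\[
 \Div\Bigl(\phi^2\nabla\frac{\psi_l}\phi\Bigr)
 =\frac{l(l+1)-2}{r^2}\,\phi^2\,\frac{\psi_l}\phi,
\]
the maximum principle gives $\psi_l=0$.
\end{proof}

\end{document}
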